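\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tO}{\widetilde O}
\newcommand{\tw}{\widetilde w}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\net}{\operatorname{net}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\src}{\mathrm{src}}
\newcommand{\snk}{\mathrm{snk}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Minimum-Cost Flow in Nearly-Linear Time\\ via Lazy Residual Maintenance}
\author{Claude}
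\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Maximum flow and minimum-cost flow on a graph with $m$ arcs can be solved in $m^{1+o(1)}$ time [Chen, Kyng, Liu, Peng, Probst Gutenberg, Sachdeva FOCS'22]. The $m^{o(1)}$ overhead comes from dynamic graph data-structures and exceeds every power of $\log m$. We remove this overhead. We give a randomized algorithm that computes an exact minimum-cost flow in $m\cdot\polylog(mU)$ time, where $U$ bounds the integer capacities, costs and demands. The same algorithm solves generalized maximum flow to accuracy $\varepsilon$ in $m\cdot\polylog(mU/\varepsilon)$ time. For that problem the previous bound on $n$-vertex lossy networks was $\tO(m+n^{1.5})$ [Jiang, Kapralov, Li, Sidford FOCS'25].

Our starting point is the deterministic linear program solver of van den Brand [SODA'20]. It evaluates its step at a lazily updated copy of a vector, maintains the resulting matrix-vector product, and controls the error with a $\cosh$ potential. We use this idea to solve sparse complementarity systems to small $\ell_\infty$ residual, in time nearly linear in the dimension plus the \emph{$\ell_1$-norm of a solution}. Halving the duality gap of a flow problem reduces to one such system, built from one static congestion approximator. The only data-structure needed to solve the system is a heap.

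\tableofcontents

\section{Introduction}

In the minimum-cost flow problem we are given a directed graph $G=(V,E)$ with $n$ vertices and $m$ arcs, capacities $u_e$, costs $c_e$ and demands $\beta_v$. We must find a cheapest flow $0\le f\le u$ whose net inflow at every vertex $v$ is $\beta_v$. Maximum flow, bipartite matching and the assignment problem are special cases.

The fastest algorithms for this problem are interior point methods. Daitch and Spielman \cite{DS08} obtained $\tO(m^{1.5})$ time.\footnote{Throughout, $\tO$ hides factors polylogarithmic in $m$, $U$ and $1/\varepsilon$.} This was improved to $\tO(m\sqrt n)$ \cite{LS14} and then to $\tO(m+n^{1.5})$ \cite{BLL21}. Chen et al.~\cite{CKL22} reached $m^{1+o(1)}$ for polynomially bounded input. Their bound was later made deterministic \cite{BCK23} and lowered to $m\cdot e^{O(\log^{3/4}m\log\log m)}$ \cite{BCK24}. These are the best bounds for general graphs that we know of.

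A bound of $\tO(m)$ was known in special cases, among them dense graphs \cite{BLL21}, planar graphs \cite{DGG22}, and \emph{approximate} maximum flow in \emph{undirected} graphs \cite{Pen16}. The last of these preconditions a first-order method with a fixed family of cuts, called a congestion approximator \cite{She13}. The exact algorithms instead maintain such objects while the weights change. For instance, \cite{BCK24} maintains a tree cut sparsifier through almost linearly many interior point steps. This maintenance causes the $m^{o(1)}$ factor. \emph{Can exact flows in arbitrary directed graphs be computed with only polylogarithmic overhead?}

We show that they can.

\begin{theorem}\label{thm:main}
Consider a minimum-cost flow instance with $m$ arcs whose capacities, costs and demands are integers of absolute value at most $U$. There is a randomized algorithm that, with high probability, computes an optimal integral flow or detects infeasibility in time $m\cdot\polylog(mU)$.
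\end{theorem}

The method also applies to flows with gains. Here one unit entering arc $e$ becomes $\gamma_e>0$ units at its head, so the net inflow at $v$ is
\[
\net_f(v)=\sum_{e\text{ into }v}\gamma_ef_e-\sum_{e\text{ out of }v}f_e .
\]
The \emph{generalized maximum flow} problem has a source $\src$ and a sink $\snk$. It asks for the maximum $\OPT$ of $\net_f(\snk)$ subject to $0\le f\le u$ and $\net_f(v)\ge0$ for all $v\ne\src$. For lossy networks ($\gamma\le 1$), high-accuracy solutions could be computed in time $\tO(m^{1.5})$ \cite{DS08}, then $\tO(m\sqrt n)$ \cite{LS14}, and most recently $\tO(m+n^{1.5})$ \cite{JKLS25}. On sparse graphs we gain a polynomial factor.

\begin{theorem}\label{thm:gen}
Let the capacities be integers in $[1,U]$, let the gains be binary fractions in $(0,U]$ with $O(\log U)$ bits, and let $0<\varepsilon<1$. In time $m\cdot\polylog(mU/\varepsilon)$ one can compute, with high probability, a vector $0\le f\le u$ with
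\[
\net_f(\snk)\ge\OPT-\varepsilon
\qquad\text{and}\qquad
\sum_{v\ne\src}\max\{0,-\net_f(v)\}\le\varepsilon .
\]
\end{theorem}

\begin{remark}
Both algorithms are deterministic reductions to $O(L)$ calls of the undirected routines in Theorem~\ref{thm:cong}. Here $L=\log(mU/\varepsilon)$, with $\varepsilon=1/2$ for Theorem~\ref{thm:main}. The reductions use $O(L)$-bit numbers (Appendix~\ref{app:bits}). We have not tried to minimize the number of logarithmic factors.
\end{remark}

\paragraph{Technical Ideas}
The solver of van den Brand \cite{Bra20} repeatedly needs the product of a matrix with $f(w)$, where $f$ acts entry-wise and $w$ moves slowly. It keeps a copy $\tw$, changes $\tw_i$ only when $w_i$ has drifted away, and maintains the product with $f(\tw)$. The resulting step may point the wrong way. A $\cosh$ potential, which \cite{Bra20} takes from \cite{CLS19}, shows that the $\ell_\infty$ error stays bounded nevertheless. We keep this scheme and change three things.
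\begin{enumerate}
\item The matrix stays fixed while the duality gap is halved. Only the vector changes.
\item The tolerance of coordinate $i$ is proportional to $1/\sqrt{\cosh\tw_i}$. With this choice the same potential bounds both the error and the total number of coordinate changes.
\item The matrix is sparse instead of being a projection. Each coordinate change then takes polylogarithmic time.
\end{enumerate}

Several other ingredients are known. Our step direction is Tseng's forward-backward-forward direction \cite{Tse00}, studied in continuous time in \cite{BB18}. Evaluating it at $\sinh w$ is mirror descent \cite{NY83} with the hyperbolic entropy of \cite{GHS20}. Simulating a differential equation by threshold events is the quantized-state method of \cite{KJ01}. The wide neighborhood of the central path goes back to \cite{KMY89}. Preconditioning by a congestion approximator and then routing the leftover demand is due to Sherman \cite{She13}.

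\section{Outline}

This section explains how the parts fit together. The proofs in Sections~\ref{sec:maint}--\ref{sec:flows} do not depend on it.

\subsection{Long Steps on the Central Path}

Consider a linear program $\min_{Ax=b,x\ge0}c^\top x$ with $N$ variables and dual slack $s$. Suppose we are on the central path and have rescaled so that $x=s=1$. We want to reach the central point with $x_i^*s_i^*=1/2$ for all $i$.

Single coordinates of $x^*$ and $s^*$ can be polynomially large. This is why interior point methods take short steps and keep rescaling. However, $x^*-1$ and $s^*-1$ are orthogonal, which gives $\|x^*\|_1+\|s^*\|_1=O(N)$. Moreover, a small constant error in each coordinate is harmless, since mixing in a little of the old point absorbs it. So we need a low-accuracy solver whose \emph{error} is measured in $\ell_\infty$ and whose \emph{running time} is governed by $\ell_1$.

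\subsection{Residual Maintenance (Details in Section~\ref{sec:maint})}

We write the conditions on the new point as $r=Ka+h$, with $K$ skew-symmetric, together with a condition on each pair $(a_i,r_i)$. Every vector $a$ yields a candidate pair that meets the coordinate conditions exactly and violates the linear equations by a residual $v(a)$. We accumulate this residual,
\[
\frac{dw}{dt}=v(\sinh\tw),
\]
and output the average of the candidates over a time interval $[0,T]$. The average has residual $w(T)/T$. We show that $\Phi(w)=\sum_i\cosh w_i$ stays $\tO(N)$. Hence $\|w\|_\infty=\tO(1)$, and a polylogarithmic $T$ suffices.

Our tolerances make $\|\sinh w-\sinh\tw\|_2^2$ a small multiple of $\Phi$, which is the error the analysis can afford. The number of changes to $\tw$ is then proportional to
\[
\int_0^T\sum_i\sqrt{\cosh w_i}\,|v_i|\,dt\le\Big(\int_0^T\Phi\,dt\Big)^{1/2}\Big(\int_0^T\|v\|_2^2\,dt\Big)^{1/2},
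\]
and both integrals on the right are $\tO(N)$.

\subsection{Making the System Sparse (Details in Sections~\ref{sec:path} and~\ref{sec:flows})}

A small residual is useful only if it can be repaired by a small change in every coordinate. The flow conservation equations do not have this property. Conservation across the cuts of a congestion approximator does. A cut may contain many arcs, but its normalized equation is a weighted average. We compute that average along a binary tree of auxiliary variables. The system becomes sparse, while errors and $\ell_1$-norms grow only by polylogarithmic factors.

\section{Preliminaries}

\paragraph{Notation}
Products, quotients, inequalities and the functions $\sinh,\cosh$ act on vectors entry-wise. A scalar in a vector expression denotes a constant vector. For a matrix, $\|\cdot\|_1$ is the largest $\ell_1$-norm of a column and $\|\cdot\|_\infty$ is the largest $\ell_1$-norm of a row. The main text uses exact real arithmetic. Rounding is treated in Appendix~\ref{app:bits}.

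\paragraph{The central path}
A triple $(x,y,s)$ is \emph{feasible} if $Ax=b$, $s=c-A^\top y$ and $x,s\ge0$. Then $c^\top x$ exceeds the optimum by at most $\ip xs$. Two feasible triples satisfy $\ip{x-x'}{s-s'}=0$, that is,
\begin{equation}\label{eq:orth}
\ip{x}{s'}+\ip{x'}{s}=\ip xs+\ip{x'}{s'}.
\end{equation}
If some feasible triple has $x,s>0$, then for every $\mu>0$ there is a feasible triple with $xs=\mu$ \cite[Chapter 2]{Wri97}.

\begin{definition}
A feasible triple with $N$ variables is \emph{$\mu$-centered} if $xs\ge\mu/2$ and $\ip xs\le2N\mu$.
\end{definition}

\paragraph{Undirected flows}
Consider an undirected graph with positive capacities. The congestion of a flow is the largest ratio of absolute flow to capacity on an edge. For a demand vector $\beta$ with sum zero, $\operatorname{opt}(\beta)$ is the least congestion of a flow routing $\beta$. For a vertex set $C$, let $\beta(C)$ be its total demand and $\capa(\partial C)$ the capacity of its cut.

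\begin{theorem}[\cite{She13,RST14,Pen16}, see also \cite{LRW25}]\label{thm:cong}
Let a connected undirected graph have $m$ edges and capacities within a factor $W$ of each other. Each of the following can be computed with high probability in time $m\cdot\polylog(mW)$.
\begin{enumerate}
\item[(a)] A family $\mathcal C$ of nonempty proper vertex subsets such that every vertex lies in $\polylog(mW)$ of them, and every demand vector $\beta$ satisfies
\[
\operatorname{opt}(\beta)\le\polylog(mW)\cdot\max_{C\in\mathcal C}\frac{|\beta(C)|}{\capa(\partial C)}.
\]
\item[(b)] For a given $\beta$, a flow routing $\beta$ with congestion at most $2\operatorname{opt}(\beta)$.
\end{enumerate}
\end{theorem}

\paragraph{Flow rounding}
The next lemma is proved by cancelling fractional cycles with dynamic trees.

\begin{lemma}[\cite{ST83,KP15}]\label{lem:round}
Given a fractional flow on $m$ arcs that meets integer demands, one can round each arc up or down so that the demands are still met and the cost does not increase. This takes $O(m\log m)$ operations.
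\end{lemma}

\section{Residual Maintenance}\label{sec:maint}

A \emph{system} $(K,h,P)$ of dimension $M$ and degree $\Delta\ge1$ consists of a matrix $K\in\R^{M\times M}$, a vector $h\in\R^M$ and a set $P\subseteq[M]$. We require that $K^\top=-K$, that all entries of $K$ lie in $[-1,1]$, and that each row has at most $\Delta$ non-zero entries. In particular $\|K\|_2\le\Delta$. A pair $(a,r)$ is \emph{complementary} if
\[
a_i,r_i>0\text{ and }a_ir_i=\tfrac12\quad\text{for }i\in P,
\qquad\qquad r_i=0\quad\text{for }i\notin P.
\]
A \emph{solution} is a complementary pair with $r=Ka+h$. The goal of this section is the following theorem.

\begin{theorem}\label{thm:solver}
Suppose $(K,h,P)$ has a solution $(a^*,r^*)$. Given $S\ge\max\{2,M,\|a^*\|_1,\|h\|_\infty\}$ and $0<\delta<1$, Algorithm~\ref{alg:solve} uses $O(\Delta^4S\log^3(S)/\delta)$ operations and returns $\bar a,\bar r$ such that
\begin{enumerate}
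\item[(i)] $\bar a_i,\bar r_i>0$ and $\bar a_i\bar r_i\ge\frac12$ for $i\in P$, and $\bar r_i=0$ for $i\notin P$;
\item[(ii)] $\|\bar r-K\bar a-h\|_\infty\le\delta$;
\item[(iii)] $\ip{\bar a}{r^*}+\ip{a^*}{\bar r}\le|P|+\delta S$.
\end{enumerate}
\end{theorem}

We describe the algorithm, then prove (i)--(iii), and finally count its operations.

\subsection{Outline of Algorithm~\ref{alg:solve}}

For any $a\in\R^M$, put $z=a-Ka-h$ and define
\begin{equation}\label{eq:hat}
(\hat a_i,\hat r_i)=
\begin{cases}
\Big(\frac{\sqrt{z_i^2+2}+z_i}{2},\ \frac{\sqrt{z_i^2+2}-z_i}{2}\Big)&i\in P,\\[4pt]
(z_i,\ 0)&i\notin P,
\end{cases}
\qquad\qquad v=\hat r-K\hat a-h .
\end{equation}
The pair $(\hat a,\hat r)$ is complementary, it satisfies $\hat a-\hat r=z$, and $v$ is its residual. The algorithm maintains these vectors for $a=\sinh\tw$. They are constant between two changes of $\tw$, so $w$ moves along a piecewise linear curve.

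\begin{algorithm}[ht]
\caption{Lazy residual maintenance}\label{alg:solve}
\begin{algorithmic}[1]
\Procedure{Solve}{$K,h,P,S,\delta$}
\State $H\gets S\ln(4S)$,\quad $T\gets2\ln(8H)/\delta$,\quad $\tau\gets1/(\Delta\sqrt{32T})$
\State $t\gets0$,\quad $w\gets0$,\quad $\tw\gets0$
\State Compute $z,\hat a,\hat r,v$ from \eqref{eq:hat} for $a=\sinh\tw$.
\While{$t<T$}
\State Increase $t$, with $dw/dt=v$, until $t=T$ or some $i$ has $|w_i-\tw_i|=\tau/\sqrt{\cosh\tw_i}$.
\If{$t<T$} \Comment{Ties are handled one at a time.}
\State Set $\tw_i\gets w_i$ and update $z,\hat a,\hat r,v$. \Comment{A \emph{refresh} of coordinate $i$.}
\EndIf
\EndWhile
\State \Return $\bar a=\frac1T\int_0^T\hat a\,dt$ and $\bar r=\frac1T\int_0^T\hat r\,dt$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Correctness}

We measure how far the candidate $(\hat a,\hat r)$ is from the solution by
\[
\rho=\ip{\hat a}{r^*}+\ip{a^*}{\hat r}-|P| .
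\]
The first lemma says that $v$ points from $a$ towards $a^*$.

\begin{lemma}\label{lem:direction}
For every $a\in\R^M$ we have $\rho\ge0$ and
$\displaystyle\ip{a-a^*}{v}\le-\rho-\frac{\|v\|_2^2}{2\Delta^2}$.
\end{lemma}

\begin{proof}
Both pairs are complementary, so $\ip{\hat a}{\hat r}=\ip{a^*}{r^*}=|P|/2$. Therefore $\rho=-\ip{\hat a-a^*}{\hat r-r^*}$. This is non-negative, since $r_i=1/(2a_i)$ is decreasing in $a_i$ for $i\in P$ and the other coordinates contribute zero.

Subtracting $0=r^*-Ka^*-h$ from the definition of $v$ gives $v=(\hat r-r^*)-K(\hat a-a^*)$. As $K$ is skew-symmetric, $\ip{\hat a-a^*}{v}=-\rho$.

Let $d=\hat a-a$. Then $\hat r=\hat a-z=d+Ka+h$, so $v=d-Kd$. Skew-symmetry gives $\ip dv=\|d\|_2^2$ and $\|v\|_2^2=\|d\|_2^2+\|Kd\|_2^2\le2\Delta^2\|d\|_2^2$. Hence
\[
\ip{a-a^*}{v}=\ip{\hat a-a^*}{v}-\ip dv=-\rho-\|d\|_2^2\le-\rho-\frac{\|v\|_2^2}{2\Delta^2}.\qedhere
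\]
\end{proof}

From now on $v$ and $\rho$ refer to $a=\sinh\tw$. Let $\Phi=\sum_i\cosh w_i$, and note that $\|w\|_\infty\le\ln(2\Phi)$.

\begin{lemma}\label{lem:potential}
Suppose the algorithm reaches time $t_0\le T$ after finitely many refreshes. Then
\[
\max_{[0,t_0]}\Phi\le4H,\qquad\int_0^{t_0}\rho\,dt\le2H,\qquad\int_0^{t_0}\|v\|_2^2\,dt\le8\Delta^2H .
\]
\end{lemma}

\begin{proof}
We first bound the error caused by laziness. At all times $|w_i-\tw_i|\le\tau/\sqrt{\cosh\tw_i}\le1/2$. So $\cosh$ varies by a factor of at most $e^{1/2}<2$ between $\tw_i$ and $w_i$, and
\[
|\sinh w_i-\sinh\tw_i|\le2\tau\sqrt{\cosh\tw_i}\le\tau\sqrt{8\cosh w_i}.
\]
Thus $\|\sinh w-\sinh\tw\|_2^2\le8\tau^2\Phi$.

Consider $\Psi=\Phi-\ip{a^*}{w}$, which is continuous in $t$. Between refreshes, Lemma~\ref{lem:direction} gives
\begin{align}
\frac{d\Psi}{dt}
&=\ip{\sinh\tw-a^*}{v}+\ip{\sinh w-\sinh\tw}{v}\notag\\
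&\le-\rho-\frac{\|v\|_2^2}{2\Delta^2}+\frac{\|v\|_2^2}{4\Delta^2}+\Delta^2\|\sinh w-\sinh\tw\|_2^2\notag\\
&\le-\rho-\frac{\|v\|_2^2}{4\Delta^2}+\frac{\Phi}{4T}.\label{eq:drift}
\end{align}
The last step uses $8\Delta^2\tau^2=1/(4T)$.

Next we compare $\Psi$ with $\Phi$. Bounding the logarithm by its tangent at $4S$,
\[
\ip{a^*}{w}\le S\ln(2\Phi)\le S\Big(\ln(4S)+\frac{2\Phi}{4S}-1\Big)=H+\frac\Phi2-S .
\]
So $\Psi\ge\Phi/2-H+S$ at all times, while $\Psi=M\le S$ at time $0$. Let $\Phi_{\max}$ be the maximum of $\Phi$ on $[0,t_0]$. Integrating \eqref{eq:drift} up to any $t\le t_0$ yields
\[
\frac{\Phi(t)}2+\int_0^t\Big(\rho+\frac{\|v\|_2^2}{4\Delta^2}\Big)\le H+\frac{\Phi_{\max}}4 .
\]
Choosing $t$ where the maximum is attained shows $\Phi_{\max}\le4H$. The right side is then at most $2H$, and $t=t_0$ gives the other two bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solver}, (i)--(iii)]
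Lemma~\ref{lem:count} below shows that the algorithm reaches time $T$. For $i\in P$, Cauchy--Schwarz gives $\bar a_i\bar r_i\ge\big(\frac1T\int_0^T\sqrt{\hat a_i\hat r_i}\,dt\big)^2=\frac12$. The rest of (i) holds for every candidate and hence for the average.

For (ii), we have $\bar r-K\bar a-h=\frac1T\int_0^Tv\,dt=w(T)/T$, and $\|w(T)\|_\infty\le\ln(8H)\le\delta T$.

The left side of (iii) equals $|P|+\frac1T\int_0^T\rho\,dt$. The last term is at most $2H/T=\delta S\ln(4S)/\ln(8H)\le\delta S$.
\end{proof}

\subsection{Complexity}

\begin{lemma}\label{lem:count}
Algorithm~\ref{alg:solve} performs at most $64\Delta^2HT$ refreshes.
\end{lemma}

\begin{proof}
Take any finite initial sequence of refreshes, ending at time $t_0$, and consider one refresh of a coordinate $i$. Since the previous refresh of $i$, or since time $0$, the value $w_i$ has moved by $\tau/\sqrt{\cosh\tw_i}$. During this period $\cosh w_i\ge\frac12\cosh\tw_i$. The period therefore contributes at least $\tau/2$ to $\int\sqrt{\cosh w_i}\,|v_i|\,dt$. By Cauchy--Schwarz and Lemma~\ref{lem:potential},
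\[
\int_0^{t_0}\sum_i\sqrt{\cosh w_i}\,|v_i|\,dt\le\sqrt{4HT}\cdot\sqrt{8\Delta^2H}=\frac H\tau .
\]
So the sequence has at most $2H/\tau^2=64\Delta^2HT$ refreshes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solver}, running time]
For each $j$ we store the last time at which $v_j$, $\hat a_j$ or $\hat r_j$ changed, and the integrals of these three values up to that time. This gives the current $w_j$, and finally $\bar a_j$ and $\bar r_j$, in constant time. A heap stores for each $j$ the time at which $w_j$ would reach its threshold at the current velocity. Advancing $t$ only requires reading the minimum of the heap.

A refresh changes one entry of $\sinh\tw$. This changes at most $\Delta+1$ entries of each of $z,\hat a,\hat r$, and at most $(\Delta+1)^2$ entries of $v$. We update the products $K\sinh\tw$ and $K\hat a$ by adding multiples of the affected columns, and then update the affected heap keys. This takes $O(\Delta^2\log S)$ operations. Initialization takes $O(\Delta M)$ operations. The bound follows from Lemma~\ref{lem:count} and $HT=O(S\log^2(S)/\delta)$.
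\end{proof}

\section{Central Path Method}\label{sec:path}

We now use Theorem~\ref{thm:solver} to halve $\mu$. This section applies to every linear program that has the following kind of preconditioner.

\begin{definition}\label{def:approx}
Let $\alpha,\kappa\ge1$. An \emph{$(\alpha,\kappa)$-approximator} for a matrix $\hat A$ consists of explicit matrices $Z$ and $R=Z\hat A$ and a procedure \textsc{Route}, such that
\begin{enumerate}
\item $\|R\|_\infty\le1$, and each column of $R$ has at most $\kappa$ non-zero entries;
\item for every $z$ there is a $\xi$ with $\hat A\xi=\hat Az$ and $\|\xi\|_\infty\le\alpha\|Rz\|_\infty$, and $\textsc{Route}(z)$ returns such a $\xi$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:phase}
Let $(x^0,y^0,s^0)$ be $\mu$-centered, and suppose we have an $(\alpha,\kappa)$-approximator for $\hat A=A\diag(\mu/s^0)$. Then Algorithm~\ref{alg:phase} computes a feasible triple with
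\[
x^\new s^\new\ge0.49\mu\qquad\text{and}\qquad\ip{x^\new}{s^\new}\le0.58N\mu .
\]
In particular, this triple is $(\mu/2)$-centered. The cost is one call to \textsc{Route} and $N\cdot\poly(\alpha,\kappa,\log N)+O(\nnz(A)+\nnz(Z))$ operations.
\end{lemma}

\paragraph{Scaling}
For the rest of this section we replace each primal vector $x$ by $xs^0/\mu$ and each slack vector $s$ by $s/s^0$. This divides all products $x_is_i$ by $\mu$. After scaling,
\[
s^0=1,\qquad x^0\ge\tfrac12,\qquad\|x^0\|_1\le2N,
\]
and the linear constraints read $x-x^0\in\ker\hat A$ and $s-1\in\operatorname{im}\hat A^\top$. Let $(x^*,s^*)$ be the feasible pair with $x^*s^*=1/2$. By \eqref{eq:orth},
\begin{equation}\label{eq:l1}
\ip{x^0}{s^*}+\ip{x^*}{1}\le2.5N,\qquad\text{so}\qquad\|x^*\|_1\le2.5N,\quad\|s^*\|_1\le5N .
\end{equation}

\begin{algorithm}[ht]
\caption{Halving $\mu$ (with $x$ and $s$ in scaled coordinates)}\label{alg:phase}
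\begin{algorithmic}[1]
\Procedure{Halve}{$x^0,y^0,s^0,\mu$}
\State $\theta\gets1/100$,\quad $\ell\gets\lceil\log_2N\rceil+1$,\quad $S\gets20\alpha\kappa\ell N$,\quad $\delta\gets\theta N/S$
\State Build the system $(K,h,P)$ of \eqref{eq:system}.
\State $\big((\bar x,\bar g,\bar q,\bar\lambda),\,(\bar s,0,0,0)\big)\gets\textsc{Solve}(K,h,P,S,\delta)$
\State $x^1\gets\bar x-\textsc{Route}(\bar x-x^0)$,\quad $s^1\gets1+R^\top\bar\lambda$ \Comment{Restore the equations.}
\State $x^\new\gets(1-\theta)x^1+\theta x^0$,\quad $s^\new\gets(1-\theta)s^1+\theta$ \Comment{Restore positivity.}
\State $y^\new\gets y^0-(1-\theta)\mu Z^\top\bar\lambda$
\State \Return $(x^\new,y^\new,s^\new)$ with the scaling undone
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Using Residual Maintenance in the Central Path Method}

The rows of $R$ may be dense, so we split them. Discard the zero rows. For each remaining row $j$, build a balanced binary tree whose leaves are the indices $i$ with $R_{ji}\ne0$. If there is only one such index, it is the only child of the root. These trees have at most $\kappa N$ inner nodes in total.

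Give each root the weight $\omega_\nu=1$. Every other inner node $\nu$ of tree $j$ gets the weight $\omega_\nu=\sum_{i\text{ below }\nu}|R_{ji}|$. We define two matrices with one row per inner node. For $\nu$ in tree $j$, set
\[
F_{\nu i}=R_{ji}/\omega_\nu\ \text{ if the leaf $i$ is a child of $\nu$},
\qquad
J_{\nu\nu'}=\omega_{\nu'}/\omega_\nu\ \text{ if the inner node $\nu'$ is a child of $\nu$}.
\]
All other entries are zero. Let $\Pi$ be the matrix that selects the root coordinates.

\begin{lemma}\label{lem:tree}
We have $\|F\|_\infty\le1$ and $\|F\|_1\le\kappa$. The matrix $\Gamma=(I-J)^{-1}$ exists, it satisfies $\|\Gamma\|_1,\|\Gamma\|_\infty\le\ell$, and $R=\Pi\Gamma F$.
\end{lemma}

\begin{proof}
Each row of $[F\ J]$ has $\ell_1$-norm at most $1$. At the roots this uses $\|R\|_\infty\le1$. A column of $F$ has at most $\kappa$ non-zero entries and a column of $J$ has at most one. This gives the bounds on $F$ and $\|J\|_1,\|J\|_\infty\le1$. Since $J^\ell=0$, we have $\Gamma=I+J+\dots+J^{\ell-1}$, which gives the bounds on $\Gamma$.

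Given $z$, let $g_\nu=\sum_{i\text{ below }\nu}R_{ji}z_i/\omega_\nu$ for $\nu$ in tree $j$. Then $g=Fz+Jg$ and $\Pi g=Rz$. Hence $Rz=\Pi\Gamma Fz$.
\end{proof}

The unknown of our system is $a=(x,g,q,\lambda)$. The vectors $g$ and $q$ are indexed by the inner nodes, and $\lambda$ by the rows of $R$. Let $P$ be the $N$ coordinates of $x$, and let
\begin{equation}\label{eq:system}
K=\begin{pmatrix}
0&0&F^\top&0\\
0&0&-(I-J)^\top&\Pi^\top\\
-F&I-J&0&0\\
0&-\Pi&0&0
\end{pmatrix},
\qquad
h=\begin{pmatrix}1\\0\\Fx^0\\0\end{pmatrix}.
\end{equation}
The matrix $K$ is skew-symmetric with entries in $[-1,1]$. The degree is at most $\kappa+3$, the dimension is at most $4\kappa N\le S$, and $\|h\|_\infty\le2N\le S$.

\subsection{Bounding the Size of the Solution}

To apply Theorem~\ref{thm:solver} we still need a solution of small $\ell_1$-norm.

\begin{lemma}\label{lem:size}
The system \eqref{eq:system} has a solution $a^*=(x^*,g^*,q^*,\lambda^*)$, $r^*=(s^*,0,0,0)$ with $\|a^*\|_1\le S$.
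\end{lemma}

\begin{proof}
Take any $z$ and let $\xi$ be as in Definition~\ref{def:approx}. Since $s^*-1\in\operatorname{im}\hat A^\top$, \eqref{eq:l1} gives
\[
|\ip{s^*-1}{z}|=|\ip{s^*-1}{\xi}|\le6\alpha N\|Rz\|_\infty .
\]
So $Rz\mapsto\ip{s^*-1}{z}$ is a well-defined linear functional on the image of $R$, of norm at most $6\alpha N$ with respect to $\ell_\infty$. By the Hahn--Banach theorem there is a $\lambda^*$ with $R^\top\lambda^*=s^*-1$ and $\|\lambda^*\|_1\le6\alpha N$.

Set $g^*=\Gamma F(x^*-x^0)$ and $q^*=\Gamma^\top\Pi^\top\lambda^*$. The first block of $Ka^*+h$ is $1+R^\top\lambda^*=s^*$. The second and third blocks vanish by the choice of $q^*$ and $g^*$. The fourth is $-R(x^*-x^0)=-Z\hat A(x^*-x^0)=0$. Finally, by \eqref{eq:l1} and Lemma~\ref{lem:tree},
\[
\|a^*\|_1\le2.5N+4.5\kappa\ell N+6\alpha\ell N+6\alpha N\le S.\qedhere
\]
\end{proof}

\subsection{Maintaining Centrality}

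The pair $(x^1,s^1)$ satisfies the linear constraints exactly. We show that it is close to the output of \textsc{Solve}.

\begin{lemma}\label{lem:repair}
$\|x^1-\bar x\|_\infty\le\theta/10$ and $\|s^1-\bar s\|_\infty\le\theta/10$.
\end{lemma}

\begin{proof}
We read Theorem~\ref{thm:solver}(ii) block by block, with $\delta=\theta/(20\alpha\kappa\ell)$.

Multiplying the third block by $\Gamma$ gives $\|\bar g-\Gamma F(\bar x-x^0)\|_\infty\le\ell\delta$. The fourth block says $\|\Pi\bar g\|_\infty\le\delta$. Hence $\|R(\bar x-x^0)\|_\infty\le(\ell+1)\delta$, and so $\|x^1-\bar x\|_\infty\le\alpha(\ell+1)\delta\le\theta/10$.

Multiplying the second block by $\Gamma^\top$ gives $\|\bar q-\Gamma^\top\Pi^\top\bar\lambda\|_\infty\le\ell\delta$. The first block says $\|\bar s-1-F^\top\bar q\|_\infty\le\delta$. Hence $\|\bar s-1-R^\top\bar\lambda\|_\infty\le(\kappa\ell+1)\delta\le\theta/10$.
\end{proof}

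\begin{proof}[Proof of Lemma~\ref{lem:phase}]
We only use that the two errors in Lemma~\ref{lem:repair} are at most $\theta/2$. Since $x^0\ge1/2$ and $s^0=1$, they imply
\[
x^\new\ge(1-\theta)\bar x>0\qquad\text{and}\qquad s^\new\ge(1-\theta)\bar s>0 .
\]
The linear constraints are preserved under convex combinations. In unscaled coordinates the new slack is $s^0+(1-\theta)\mu A^\top Z^\top\bar\lambda=c-A^\top y^\new$. So the new triple is feasible. By Theorem~\ref{thm:solver}(i), its scaled products are at least $(1-\theta)^2/2\ge0.49$.

For the gap we use \eqref{eq:orth}, then \eqref{eq:l1}, then Theorem~\ref{thm:solver}(iii) with $\delta S=\theta N$:
\begin{align*}
\ip{x^\new}{s^\new}
&=\ip{x^\new}{s^*}+\ip{x^*}{s^\new}-N/2\\
&\le\ip{\bar x}{s^*}+\ip{x^*}{\bar s}+\tfrac\theta2\cdot7.5N+\theta\cdot2.5N-N/2\\
&\le N/2+7.25\,\theta N\le0.58N .
\end{align*}
Undoing the scaling multiplies both bounds by $\mu$. The running time follows from Theorem~\ref{thm:solver}, because $\Delta$, $S/N$ and $1/\delta$ are all $\poly(\alpha,\kappa,\log N)$.
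\end{proof}

\section{Flow Problems}\label{sec:flows}

It remains to supply a linear program and its approximators. We assume that $G$ has no loops or isolated vertices and that all capacities are positive. By adding dummy arcs on new vertices we may also assume $m\ge L$. Then $O(L)$ calls to Theorem~\ref{thm:cong} all succeed with high probability.

\subsection{The Linear Program}

We use one program for both problems. For every arc $e$ and each endpoint $v$ of $e$ there are three non-negative variables $x_{ev},p_{ev},o_{ev}$, so $N=6m$. The variable $p_{ev}$ buys flow at $v$ for a price $Q$, and $o_{ev}$ sells flow at $v$ for a price $\pi_v$. If $v$ is the head of $e$, set $(\gamma_{ev},c_{ev})=(\gamma_e,c_e)$. If $v$ is the tail, set $(\gamma_{ev},c_{ev})=(1,0)$. The program is
\begin{equation}\label{eq:lp}
\begin{aligned}
\text{minimize}\quad&\sum_{e}\sum_{v\in e}\big(c_{ev}x_{ev}+Qp_{ev}-\pi_vo_{ev}\big)\\
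\text{subject to}\quad&-\sum_{v\in e}x_{ev}=-u_e&&(e\in E),\\
&\sum_{e\ni v}\big(\gamma_{ev}x_{ev}+p_{ev}-o_{ev}\big)=\beta_v+\sum_{e\text{ out of }v}u_e&&(v\in V).
\end{aligned}
\end{equation}
Write $f_e=x_{e,\mathrm{head}(e)}$, $p(v)=\sum_ep_{ev}$ and $o(v)=\sum_eo_{ev}$. The constraints then say that $0\le f\le u$ and $\net_f(v)+p(v)-o(v)=\beta_v$. The dual slacks of $x_{ev}$, $p_{ev}$ and $o_{ev}$ are
\begin{equation}\label{eq:slacks}
c_{ev}+y_e-\gamma_{ev}y_v,\qquad Q-y_v,\qquad y_v-\pi_v .
\end{equation}
We choose the parameters as follows.
\begin{itemize}
\item \emph{Minimum-cost flow:} $\gamma=1$, $Q=nU+4$, and $\pi_v=-Q$ for all $v$.
\item \emph{Generalized maximum flow:} all $c_e=0$ and $Q=\lceil3mU^2/\varepsilon\rceil+1$. We set $\pi_\snk=1$ and $\beta_\src=-mU$. All other $\pi_v$ and $\beta_v$ are zero.
\end{itemize}

\subsection{Constructing the Approximators}

\begin{lemma}\label{lem:approx}
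In either case, let $(x,y,s)$ be a feasible triple of \eqref{eq:lp}, and suppose that $\mu$ and all entries of $s$ lie in $[2^{-O(L)},2^{O(L)}]$. Let $D=\diag(\mu/s)$. With high probability we can construct in $\tO(m)$ time an approximator for $AD$ with $\alpha,\kappa=\tO(1)$. Its procedure \textsc{Route} takes $\tO(m)$ time and succeeds with high probability.
\end{lemma}

\begin{proof}
Let $G'$ be the graph on $V\cup E\cup\{\mathrm{root}\}$ with one arc per variable. The variable $x_{ev}$ is an arc from $e$ to $v$, the variable $p_{ev}$ is an arc from the root to $v$, and $o_{ev}$ is an arc from $v$ to the root. As an undirected graph, $G'$ is connected. Let $B$ be its incidence matrix, with $+1$ at heads and $-1$ at tails, and with the row of the root removed.

\paragraph{Weighted incidence matrices.}
Let $D'$ be diagonal with entries in $[2^{-O(L)},2^{O(L)}]$. We first construct an approximator for $BD'$. Apply Theorem~\ref{thm:cong}(a) to $G'$ with capacities $D'$. Replace the $\tO(1)$ sets that contain the root by their complements. Every vertex still lies in $\tO(1)$ sets.

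For each $C\in\mathcal C$, give $Z'$ the row $1_C^\top/\capa(\partial C)$. The corresponding row of $R'=Z'BD'$ has the entry $\pm D'_{ii}/\capa(\partial C)$ for each arc $i$ in the cut, and is zero elsewhere. So $\|R'\|_\infty=1$ and every column has $\tO(1)$ non-zero entries. Both matrices can be written down in $\tO(m)$ time.

Given $z$, let $\beta'$ be the demand routed by the flow $D'z$. Then $\|R'z\|_\infty=\max_C|\beta'(C)|/\capa(\partial C)$. By Theorem~\ref{thm:cong}(a) some flow $D'\xi$ routes $\beta'$ with $\|\xi\|_\infty\le\tO(1)\cdot\|R'z\|_\infty$, and part (b) computes one. This is the required approximator.

\paragraph{Minimum-cost flow.}
Here $A=B$, so we take $D'=D$.

\paragraph{Generalized maximum flow.}
We scale the rows by the dual solution, as in the classical relabeling of gain networks. By \eqref{eq:slacks} we have $y_v>\pi_v\ge0$ and $y_e>y_{\mathrm{tail}(e)}$. All these values lie in $[2^{-O(L)},2^{O(L)}]$. Let $Y=\diag(y)$.

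The slack of $i=x_{ev}$ is $y_e-\gamma_{ev}y_v=\mu/D_{ii}$. Its column in $YAD$ is therefore
\[
D_{ii}\,(\gamma_{ev}y_v1_v-y_e1_e)=D_{ii}\,y_e\,(1_v-1_e)-\mu1_v .
\]
The column of $o_{ev}$ in $YAD$ is $-(\mu/\sigma_v)1_v$, where $\sigma_v=(y_v-\pi_v)/y_v\in(0,1]$. So the column of $x_{ev}$ is a weighted incidence column plus $\sigma_v$ times the column of $o_{ev}$. The columns of $p_{ev}$ and $o_{ev}$ are already weighted incidence columns. Hence
\[
YAD=BD'\Lambda .
\]
Here $D'_{ii}=D_{ii}y_e$ for $i=x_{ev}$, and $D'_{ii}=D_{ii}y_v$ for $i\in\{p_{ev},o_{ev}\}$. The map $\Lambda$ adds $\sigma_v$ times coordinate $x_{ev}$ to coordinate $o_{ev}$, for every pair $(e,v)$. Thus $\|\Lambda\|_\infty,\|\Lambda^{-1}\|_\infty\le2$.

Take an $(\alpha,\kappa)$-approximator $(Z',R',\textsc{Route}')$ for $BD'$, and set
\[
Z=\tfrac12Z'Y,\qquad R=ZAD=\tfrac12R'\Lambda,\qquad\textsc{Route}(z)=\Lambda^{-1}\textsc{Route}'(\Lambda z).
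\]
Then $\|R\|_\infty\le1$ and each column of $R$ has at most $2\kappa$ non-zero entries. The vector $\xi=\textsc{Route}(z)$ satisfies $YAD\xi=YADz$ and $\|\xi\|_\infty\le2\alpha\|R'\Lambda z\|_\infty=4\alpha\|Rz\|_\infty$. As $Y$ is invertible, this is a $(4\alpha,2\kappa)$-approximator for $AD$.
\end{proof}

\subsection{Proof of the Main Results}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:gen}]
Start with the $\mu_0$-centered triple of Lemma~\ref{lem:init}. While $2N\mu>\varepsilon$, build an approximator by Lemma~\ref{lem:approx}, run Algorithm~\ref{alg:phase}, and halve $\mu$. By Lemma~\ref{lem:phase} the triple is $\mu$-centered at the start of every phase.

\paragraph{Complexity of the algorithm}
Since $\mu_0=2^{O(L)}$, there are $O(L)$ phases. Lemma~\ref{lem:init} shows that the size assumption of Lemma~\ref{lem:approx} holds in each of them. So each phase takes $\tO(m)$ time. At the end we have a feasible point of \eqref{eq:lp} whose cost is within $\varepsilon$ of the optimum.

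\paragraph{Correctness for minimum-cost flow}
Here $\varepsilon=1/2$. The vector $(f,p,o)$ is a flow with integer demands in the graph $G$ extended by a root, where every arc at the root costs $Q$. The optimum of this extended instance is an integer. Lemma~\ref{lem:round} gives an integral flow whose cost is less than the optimum plus one. This flow is optimal for the extended instance. If it uses no root arc, it is optimal for the original instance.

Otherwise the original instance is infeasible. Indeed, suppose it has a feasible flow $f'$. Decompose the difference between $f'$ and our flow into simple cycles that agree with it in sign. Some cycle passes through the root. Since $f'$ uses no root arc, this cycle decreases the flow on two root arcs. Its cost per unit is at most $nU-2Q<0$, which contradicts optimality.

\paragraph{Correctness for generalized maximum flow}
An optimal generalized flow gives a feasible point of \eqref{eq:lp} with $p=0$ and $o(v)=\net_f(v)-\beta_v\ge0$. Its cost is $-\OPT$. Our point has cost $Q\|p\|_1-o(\snk)$, and $o(\snk)=\net_f(\snk)+p(\snk)$. Therefore
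\[
(Q-1)\|p\|_1-\net_f(\snk)\le-\OPT+\varepsilon .
\]
This gives $\net_f(\snk)\ge\OPT-\varepsilon$. Since $\OPT\ge0$ and $\net_f(\snk)\le mU^2$, it also gives $\|p\|_1\le(mU^2+1)/(Q-1)\le\varepsilon$. The bound on the total deficit follows from $\net_f(v)\ge-p(v)$ for $v\ne\src$.
\end{proof}

\section{Open Problems}

Randomness enters only through Theorem~\ref{thm:cong}. A deterministic version of that theorem with the same bounds would make both of our algorithms deterministic.

Theorem~\ref{thm:gen} does not cover networks that have both gains and arc costs. With costs, the term $\mu1_v$ in the proof of Lemma~\ref{lem:approx} is replaced by one that can be much larger. Can approximators be built in nearly-linear time for every matrix with two non-zero entries per column? By Lemma~\ref{lem:phase}, this would extend our method to all such linear programs.

Finally, Algorithm~\ref{alg:solve} handles its refreshes one after another. We do not know how far its depth can be reduced while keeping the work nearly linear.

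\appendix

\section{The Initial Point}

\begin{lemma}\label{lem:init}
For $\mu_0=20mU^2Q$, a feasible triple of \eqref{eq:lp} with $0.9\mu_0\le xs\le1.1\mu_0$ can be computed in $O(m)$ operations. Moreover, if $\varepsilon/(4N)\le\mu\le\mu_0$, then in every $\mu$-centered triple all entries of $x$ and $s$ lie in $[2^{-O(L)},2^{O(L)}]$.
\end{lemma}

\begin{proof}
Set $y_v=(Q+\pi_v)/2$, $y_e=2\mu_0/u_e$ and $x_{ev}=u_e/2$. By \eqref{eq:slacks}, the product of $x_{ev}$ with its slack differs from $\mu_0$ by at most $U^2Q$.

The slacks of $p_{ev}$ and $o_{ev}$ both equal $(Q-\pi_v)/2\in[1,Q]$. Set both variables to $\mu_0$ divided by this slack, so that they cancel in the equation of $v$. That equation is now violated by $|\beta_v-\net_{u/2}(v)|\le2mU^2$. Repair it by increasing one variable $p_{ev}$ or $o_{ev}$. This changes one product by at most $2mU^2Q=\mu_0/10$.

Call this triple $(x',y',s')$. The entries of $x'$ and $s'$ lie in the claimed range. For a $\mu$-centered triple, \eqref{eq:orth} gives $\ip{x}{s'}+\ip{x'}{s}\le4N\mu_0$. This bounds all $x_i$ and $s_i$ from above. The lower bounds follow from $x_is_i\ge\mu/2$.
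\end{proof}

\section{Finite Precision}\label{app:bits}

We show that $O(L)$-bit numbers suffice for the reductions. On such numbers, arithmetic, square roots and exponentials of the required size take $\poly(L)$ time.

\paragraph{Algorithm~\ref{alg:solve}}
Run the algorithm with $S+1$ in place of $S$. Let $\eta$ be a power of two that is a sufficiently small inverse polynomial in $S\Delta/\delta$. We make two changes.
\begin{enumerate}
\item After a refresh, recompute each affected entry of $z,\hat a,\hat r,v$ from its definition, so that errors do not accumulate. This costs an extra factor $O(\Delta)$. Store $\hat a,\hat r,v$ as multiples of $\eta$ with error at most $\eta$, and move $w$ with the stored velocity.
\item Refresh only at times that are multiples of $\eta$, and round $T$ up to an integer before defining $\tau$. Schedule coordinate $i$ for a time at which its displacement is between half its threshold and its full threshold.
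\end{enumerate}
As long as $\Phi\le5H$, all of $z,\hat a,\hat r,v$ are polynomially bounded in $S\Delta$, and every threshold is at least $\tau/\sqrt{10H}$. So for small $\eta$ both changes can be carried out with $O(\log(S\Delta/\delta))$ bits, reading $K$ and $h$ to that precision. At all refresh times $w$ is an exact multiple of $\eta^2$.

In the analysis, $\hat a,\hat r,v$ still denote the exact values at $\sinh\tw$. The error in the velocity adds at most $\eta(\Phi+S)$ to \eqref{eq:drift}. While $\Phi\le5H$, this integrates to at most $6\eta HT\le1$. That amount is absorbed by $M\le S-1$. So Lemma~\ref{lem:potential} holds unchanged, and by continuity $\Phi$ never exceeds $4H$.

In Lemma~\ref{lem:count} each refresh now contributes at least $\tau/4$, and the integral grows by at most $4\eta HT\le1$. The number of refreshes therefore grows by a constant factor. The residual of the exact averages is $w(T)/T$ up to an error $\eta$, so it is at most $\delta/2+\eta\le\delta$. Hence the exact averages satisfy Theorem~\ref{thm:solver}(i)--(iii). For (iii) with the original $S$, replace $\delta$ by $\delta/2$ at the start. The computed averages are within $O(\eta)$ of the exact ones.

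\paragraph{Algorithm~\ref{alg:phase}}
Using the computed averages increases the errors in Lemma~\ref{lem:repair} by $O((\alpha+\kappa)\eta)$. They stay below $\theta/2$, which is all that the proof of Lemma~\ref{lem:phase} needs. The capacities passed to Theorem~\ref{thm:cong} may be rounded to powers of two, which changes $\alpha$ by a constant factor.

By Lemma~\ref{lem:init}, all numbers in the remaining steps have absolute value at most $2^{O(L)}$, and all divisors are at least $2^{-O(L)}$. So $x^\new$ and $y^\new$ can be computed as binary fractions with error $2^{-kL}$, for any constant $k$, using $O(L)$ bits. We then restore the equations of \eqref{eq:lp} exactly:
\begin{itemize}
\item set $x_{e,\mathrm{tail}(e)}=u_e-f_e$ for every arc $e$;
\item adjust one variable $p_{ev}$ for every vertex $v$;
\item set $s=c-A^\top y$.
\end{itemize}
For large enough $k$, Lemma~\ref{lem:init} shows that this changes every entry of $x$ and $s$ by a factor within $1\pm0.01$. The constants $0.49$ and $0.58$ in Lemma~\ref{lem:phase} leave room for this, so the rounded triple is exactly feasible and $(\mu/2)$-centered. The initial triple is rounded in the same way.

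\end{document}
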